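# Generating all taut foliations by refilling solid tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari asked for a list of operations that generates every taut foliation from an explicit family. We give such a list. Any two co-oriented taut foliations of closed oriented 3-manifolds are related, through taut foliations, by two local operations and their inverses: refilling a solid torus with two cusps, and adding a handle to the leaves along a closed transversal. Thus every such foliation is obtained from the fibration of the 3-torus. For smooth foliations, the smooth versions of these operations generate exactly foliated cobordism.

The main step is to arrange that an arbitrary knot lies in a region with two cusps, so that surgery on it leaves the rest of the foliation unchanged.

## 1. Introduction

Any two closed oriented 3-manifolds are related by Dehn surgery [Li], and any two contact 3-manifolds are related by contact surgery [DG]. Many ways of building one taut foliation from another are known [Ga2], but we know of no list that has been shown to produce them all. Calegari posed this problem, which we paraphrase.

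**Question 1.1** [C1, Question 9.2]. Is there a collection of fundamental operations, and an explicit family of base foliations, from which every tautly foliated 3-manifold can be obtained?

Throughout, ambient 3-manifolds are closed, connected and oriented, and foliations are co-oriented. We treat two categories together. When $r=0$, foliations are topological and are considered up to homeomorphism. When $r=\infty$, they are smooth and are considered up to diffeomorphism. All such maps preserve orientation and co-orientation. Write $I=[0,1]$.

**Definition 1.2.** A *cusped solid torus* in $\mathcal F$ is an embedded $A\times I$, with $A$ an annulus, that $\mathcal F$ foliates by the annuli $A\times\{t\}$. The two components of $\partial A\times I$ are its *cusps*. To *refill* it is to remove it and glue it back by one of the following maps, extended by the identity over the rest of its boundary:

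1. a Dehn twist of $A\times\{1\}$ (a *twist*);
2. $\mathrm{id}\times h$ on one cusp, where $h$ is a $C^r$ automorphism of $I$ supported in the interior (a *shear*).

A twist is a Dehn surgery on the core. A shear leaves the manifold unchanged.

**Definition 1.3.** A closed transversal has a neighbourhood $D^2\times S^1$ foliated by meridian disks. To *stabilize* $\mathcal F$ is to replace this neighbourhood by $T_0\times S^1$, foliated by copies of the one-holed torus $T_0$.

A *move* is a refilling, a stabilization, or the inverse of a stabilization. Our main result answers Question 1.1 with a single base foliation.

**Theorem 6.7.** *Any two topological taut foliations are related by a finite sequence of moves through taut foliations. In particular, each is obtained in this way from the fibration of $T^3$ by tori.*

In the smooth category there is an obstruction, and we determine it exactly.

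**Theorem 6.8.** *Two smooth taut foliations are related by smooth moves through taut foliations if and only if they are foliated cobordant. Each is so related to a foliated circle bundle over a surface whose holonomy is supported in an arc.*

The Godbillon–Vey number takes every real value [T1], so a smooth base family must be uncountable. Calegari also asks for a notion of cobordism suited to taut foliations [C1]. By Theorem 6.8, any notion that is at least as fine as ordinary cobordism and that permits these moves coincides with ordinary cobordism. We do not address the classical question of whether the Godbillon–Vey number classifies cobordism.

Twists are needed only to change the manifold or the homotopy class of the plane field.

**Corollary 6.4.** *Topological taut foliations of one manifold with homotopic plane fields are related by moves other than twists.*

Finally, a short independent argument answers the neighbouring question [C1, Question 9.1] of whether one fixed manifold is obtained from every tautly foliated manifold by surgery on a transverse link.

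**Proposition 7.1.** *Given a taut foliation of $N$, every 3-manifold is obtained from $N$ by surgery on a link transverse to it.*

Our description of refilling in terms of two cusps follows Delman and Roberts [DR]. They place a knot in a complementary region with two cusps. The lamination outside this region then persists when the Dehn filling is changed. Their construction uses special features of the knot, and it must, since L-space knots are not persistently foliar. We show that after stabilizations, their inverses, and shears, any framed link lies in such regions (Corollary 6.6). The surgery theory of 3-manifolds can then be carried out on the foliations themselves. Stabilization is a close relative of the connected sum of foliations in [DR, Proposition 4.1].

The closest earlier results differ from ours in one of two ways. Gabai's hierarchies [Ga1] build foliations of finite depth from products, and his internal hierarchies relate Haken manifolds to products by cutting and regluing surfaces [Ni]. Neither reaches a general taut foliation. The theorems of Mather and Thurston [M2, T2, T3] apply to all foliations, but they give cobordisms or homotopies of Haefliger structures, and their constructions in dimension three introduce Reeb components.

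Our sequences of moves interleave stabilizations with their inverses.

**Question 1.4.** Do any two topological taut foliations have stabilizations that are related by refillings alone?

## 2. Acknowledgements

The proof borrows several ideas. Foliations with holes, each hole lying on a closed transversal, come from Thurston [T3]. He fills the holes using Reeb components, while we use handles. Absorbing holonomy into handles by commutators, and shearing along transverse surfaces, are used throughout [Ga1, Ga2]. The spine of Section 5 is Ishii's [Is]. Open books and suspension blocks were combined by Laudenbach and Meigniez [LM] in their study of Haefliger structures.

## 3. Preliminary definitions

### 3.1. Foliations and flows

A foliation is *taut* if every leaf meets a closed transversal. Equivalently, it has no *dead end*: a compact submanifold whose nonempty boundary consists of leaves, all co-oriented inward. The boundary leaves of a dead end meet no closed transversal. In a taut foliation, any two points are joined by a positive transversal, and some closed transversal meets every leaf.

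We write $\mathcal F\sim\mathcal F'$ if the two foliations are joined by a sequence of moves through taut foliations, each move being performed in the complement of some closed transversal. The last condition is a convenience for Lemma 4.2.

A flow is *conservative* if it is smooth, nonsingular, and preserves a volume form. Up to reparametrization, conservative flows are the oriented kernels of nowhere zero closed 2-forms. By Poincaré recurrence, their recurrent points are dense. We use the following results.

**(F1)** A smooth taut foliation is transverse to a conservative flow [Su]. A topological taut foliation is isotopic to one of class $C^{\infty,0}$ that is transverse to a conservative flow [C2, KR].

**(F2)** Conservative flows that are homotopic as nonsingular vector fields are joined by a smooth path of conservative flows.

To obtain (F2), fix a closed 2-form $\eta$. The relation $\eta+d\alpha\neq0$ on 1-forms $\alpha$ is open and ample, since its complement meets each principal subspace in codimension at least two. By Gromov's convex integration [Gr; EM], the inclusion of the nowhere zero closed forms of class $[\eta]$ into all nowhere zero 2-forms is a bijection on path components. To change the class, take a nowhere zero exact form $\omega$, deform it to $\omega+\epsilon\eta$, and rescale by $1/\epsilon$.

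**(F3)** Every nonsingular vector field is homotopic to a conservative one that is positively transverse to the pages of an open book and positively tangent to its binding. The open book may be replaced by any positive stabilization of it.

Indeed, every homotopy class of plane fields contains a positive contact structure, by Lutz and Martinet [Ge]. Take a Reeb field adapted to a supporting open book [Gi].

### 3.2. Blocks

Let $G$ be the discrete group of compactly supported $C^r$ automorphisms of $\mathbb R$. We identify $\mathbb R$ with the interior of any oriented interval. Two such identifications agree on a given compact set up to an element of $G$, so the choice does not affect homology classes.

**(G1)** $G$ is perfect [M1, M2, T2].

**(G2)** If $r=0$, then $H_2(G;\mathbb Z)=0$ [M1].

A smooth foliation of a 3-manifold has a fundamental class in $H_3(B\overline\Gamma_1;\mathbb Z)$, where $B\overline\Gamma_1$ classifies smooth co-oriented Haefliger structures of codimension one. Two foliations are *foliated cobordant* if these classes agree. By Thurston's theorem [T3], this is the usual notion.

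**(G3)** If $r=\infty$, there is an isomorphism $\mu:H_2(G;\mathbb Z)\to H_3(B\overline\Gamma_1;\mathbb Z)$. It takes the class of a representation of a closed surface group to the class of the associated foliated circle bundle [M2, T2].

Let $\Sigma$ be a compact connected oriented surface with one boundary circle. A *block* in $\mathcal F$ is an embedded $\Sigma\times I$ in which $\mathcal F$ is transverse to the $I$-fibers and is the product foliation near $\Sigma\times\partial I$. With a base point in $\partial\Sigma$, it has a holonomy representation $\rho:\pi_1\Sigma\to G$. Write $\partial\rho$ for the holonomy around the boundary.

Given the foliation on the boundary of the block, $\rho$ determines the foliation inside, up to a fiber-preserving map that fixes the boundary. Every representation with the correct value of $\partial\rho$ occurs.

We write $(\rho_1,\dots,\rho_k)$ for the representation of a boundary connected sum that restricts to $\rho_i$ on the $i$th summand. We write $1$ for a trivial representation and $\bar\rho$ for the mirror image of $\rho$, so that $\partial\bar\rho=(\partial\rho)^{-1}$.

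Call $\rho$ *closed* if $\partial\rho=1$. Capping $\Sigma$ with a disk then gives a class $[\rho]\in H_2(G;\mathbb Z)$, and every class arises in this way. Call $\rho$ *null* if it is closed and $[\rho]=0$. For any $\rho$, the doubles $(\rho,\bar\rho)$ and $(\bar\rho,\rho)$ are null, because they extend over the handlebody $\Sigma\times I$.

A block is *threaded* if some closed transversal meets it in exactly one fiber over $\partial\Sigma$. Stabilizing along parallel copies of this transversal enlarges the block by as many handles with trivial holonomy as we wish.

**Lemma 3.1.** *Stabilizing a taut foliation, or changing its holonomy inside a threaded block, gives a taut foliation.*

*Proof.* Every leaf that meets the modified region meets a closed transversal. The boundary of a dead end of the new foliation would therefore miss that region, and would bound a dead end of the old one. ∎

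## 4. Any two fillings of a block differ by a homology class

**Lemma 4.1.** *Suppose that the holonomy of a threaded block in a taut foliation is null on a subsurface $\Sigma'$ with one boundary circle. Then this holonomy can be made trivial by stabilizations, their inverses, and shears, with no net change outside $\Sigma'\times I$.*

*Proof.* A simple closed curve $c$ with trivial holonomy has a neighbourhood $A$ such that the part of the block over $A$ is a cusped solid torus. So we may shear along $c$ by any element of $G$.

Let $\tau$ be the holonomy on $\Sigma'$, and let $\widehat\Sigma'$ be the capped surface. Oriented bordism and homology agree in degree two. Hence $\tau$ extends over a compact connected oriented 3-manifold $W$ with boundary $\widehat\Sigma'$.

Write $W$ as the union of a boundary collar, $k$ one-handles attached inside the capping disk, and a handlebody. The boundary of the handlebody is $\widehat\Sigma'$ with $k$ extra handles. The induced representation $\tau'$ is trivial on the belt circle of each extra handle.

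Stabilize $k$ times, and join the new handles to $\Sigma'$ by bands. One shear along the belt circle of each new handle changes $(\tau,1)$ into $\tau'$.

Now choose a complete system of meridians of the handlebody, disjoint from the remaining capping disk. These curves have trivial holonomy. Cutting along them leaves a planar surface over which the foliation is a product, and the foliation is recovered by regluing along each meridian by an element of $G$. Shearing by the inverses of these elements makes the holonomy trivial. Finally, remove the $k$ handles.

Every intermediate foliation is taut by Lemma 3.1, and every move misses a parallel copy of the threading transversal. ∎

Thus we may create and cancel null representations in a threaded block.

Let $\mathcal F$ be taut and let $x\in H_2(G;\mathbb Z)$. Represent $x$ by a closed representation $\tau$ of a surface $\Sigma$. Stabilize along parallel copies of a closed transversal $\gamma$ to obtain a tube $\Sigma\times S^1$. Choose an arc $J\subset S^1$, and give $\Sigma\times J$ the holonomy $\tau$. Denote the resulting taut foliation by $\mathcal F\cdot x$.

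**Lemma 4.2.** *This construction defines an action of $H_2(G;\mathbb Z)$ on the set of $\sim$-classes.*

*Proof.* Suppose $\tau$ and $\tau'$ are closed and $[\tau]=[\tau']$. In a threaded block, Lemma 4.1 gives
$$(\tau,1,1)\ \sim\ (\tau,\bar\tau',\tau')\ \sim\ (1,1,\tau').\tag{1}$$
Handles that carry no holonomy can afterwards be removed. So the choice of $\tau$ does not matter.

Applying (1) to a representation supported in a subinterval shows that $J$ may be shrunk or enlarged. Hence it may be moved anywhere in $S^1$.

Suppose that disjoint closed transversals $\gamma$ and $\gamma'$ meet a common leaf. Stabilize along both, and join the two tubes by an arc in that leaf whose interior misses them. A thin neighbourhood of this arc and of the two cross-sections at its ends is a threaded block. By (1), the holonomy may be transferred from one tube to the other. Any two choices of transversal can be compared in this way with a third that meets every leaf.

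Finally, suppose $\mathcal F'$ is obtained from $\mathcal F$ by one move. Choose $\gamma$ outside the region of the move. The same move then takes $\mathcal F\cdot x$ to $\mathcal F'\cdot x$. Clearly $\mathcal F\cdot0\sim\mathcal F$. Using parallel tubes gives $(\mathcal F\cdot x)\cdot y\sim\mathcal F\cdot(x+y)$. ∎

Write $\mathcal F\approx\mathcal F'$ if $\mathcal F'\sim\mathcal F\cdot x$ for some $x$. This is an equivalence relation. **When $r=0$ it coincides with $\sim$**, by (G2).

**Proposition 4.3.** *If taut foliations $\mathcal F$ and $\mathcal F'$ agree outside a common threaded block, then $\mathcal F\approx\mathcal F'$.*

*Proof.* Their holonomies $\rho$ and $\rho'$ have the same boundary value, so $(\bar\rho,\rho')$ is closed. Let $x$ be its class. Then $\mathcal F\cdot x$ contains the enlarged block $(\rho,\bar\rho,\rho')$. Three applications of Lemma 4.1 give
$$(\rho,\bar\rho,\rho')\ \sim\ (1,1,\rho')\ \sim\ (\rho',\bar\rho',\rho')\ \sim\ (\rho',1,1).$$
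The last foliation is obtained from $\mathcal F'$ by stabilizations. ∎

## 5. Screens, spines and perforated foliations

Fix a conservative flow $\Phi$ on $M$. It need not be transverse to any foliation, so we allow holes.

A *box* is an embedded $D^2\times I$ whose $I$-fibers are positively oriented orbit segments.

**Definition 5.1.** A *perforated foliation* $\mathcal H$ transverse to $\Phi$ consists of finitely many disjoint boxes, called *holes*, and a $C^{\infty,r}$ foliation positively transverse to $\Phi$, defined outside the holes and near their boundaries. We require the top and bottom of each hole to lie in leaves.

The foliation is a product near the top and bottom of a hole, so the holonomy around its side lies in $G$. We may *shrink* a hole towards any interior fiber, extending the foliation radially.

Inside a box, a transverse foliation is a family of graphs $p\mapsto u(p,t)$, with $u$ increasing in $t$. Convex combinations of such functions, with coefficients depending only on $p$, are of the same kind. We use this to patch foliations together.

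A *screen* is a compact smooth surface $Z\subset M$, transverse to $\Phi$, whose interior meets every forward orbit. By compactness, it meets every sufficiently long orbit segment.

**Lemma 5.2.** *Let $Y$ be a compact surface transverse to $\Phi$. There is a screen disjoint from $Y$ that consists of disks. Given a perforated foliation $\mathcal H$, these disks may be chosen in its leaves and away from its holes.*

*Proof.* Choose finitely many small boxes whose interiors together meet every forward orbit. If $\mathcal H$ is given, take foliated boxes outside its holes. This is possible because every orbit leaves every hole.

Treat the boxes in turn. Every fiber of the current box contains an interior point missing $Y$ and the disks already chosen. By compactness, finitely many small horizontal disks at distinct heights miss those surfaces and have interiors meeting every fiber of the box. Add these disks. ∎

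The interior of a screen $Z$ cuts the orbits into segments of bounded length, which we call *fibers*. After a small perturbation of $\partial Z$, the space of fibers is a branched standard spine $B$ [Is]. Its double points are the fibers that pass through one point of $\partial Z$, and its triple points are those that pass through two.

Triangulate $B$ finely, with its branch locus in the 1-skeleton. This divides $M$ into the following pieces.

- Over a vertex lies a single fiber.
- Over an edge outside the branch locus lies a vertical rectangle with top and bottom in $Z$. Over a branch edge lie two such rectangles, separated by an arc of $\partial Z$.
- Over an open triangle lies a vertical prism with top and bottom in $Z$.

A *flat germ* along a transverse surface $Y$ is a product foliation of a neighbourhood of $Y$, transverse to $\Phi$, that contains $Y$ in its leaves.

**Lemma 5.3.** *Any flat germ along a compact transverse surface $Y$, possibly empty, extends to a perforated foliation transverse to $\Phi$. The extension can be chosen smooth if the germ is.*

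*Proof.* By Lemma 5.2, add disks with smooth flat germs to obtain a screen $Z$.

In a thin box around each vertex fiber, choose a family of graphs that agrees with the given germ near the finitely many points of $Z$ on that fiber.

In a thin box around each rectangle, the foliation is now prescribed near the top, the bottom and the two vertical sides. Parametrize the leaves near the two vertical sides so that, near the top and bottom, the parameters agree with those of the germ. Then patch using a partition of unity along the edge.

The foliation is now defined near the boundary of every prism. Take a slightly smaller box in each prism as a hole. ∎

## 6. Any two taut foliations are related by moves

In Sections 6.1 and 6.2 we associate a $\approx$-class of taut foliations to every conservative flow. In Section 6.3 we show that it is unchanged by homotopy, and in Section 6.4 that it is unchanged by surgery. The theorems follow in Section 6.5.

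### 6.1. Completing a perforated foliation

Let $\mathcal H$ be a perforated foliation transverse to $\Phi$. A transversal that passes through a hole from bottom to top can be diverted to run just outside its side, using the product collars at its two ends.

Choose a recurrent point just above the interior of the top of a hole $C$. Follow its orbit until it returns nearby, having just passed through $C$, and close it up in the collar. Divert all its other passages through holes. The result is a closed transversal $\gamma_C$ that meets $C$ in one fiber and misses the other holes. By general position, these curves may be taken embedded and disjoint.

Given any such system of curves, replace a thin neighbourhood of each $\gamma_C$ by $\Sigma_C\times S^1$, where $\Sigma_C$ has one boundary circle. Outside the hole, foliate the new tube by copies of $\Sigma_C$. The hole becomes a copy of $\Sigma_C\times I$.

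Fill this copy as a block whose boundary holonomy is the holonomy around $C$. By (G1), this is possible when $\Sigma_C$ has large enough genus. We call any foliation obtained in this way a *completion* of $\mathcal H$.

A completion is taut. A leaf that meets one of the new blocks or tubes meets a closed transversal parallel to some $\gamma_C$. Any other leaf is crossed by a recurrent orbit of $\Phi$. This orbit can be closed up, diverted around the holes, and pushed off the tubes along leaves.

Each of the new blocks is threaded, by a parallel copy of $\gamma_C$ diverted to its side.

**Lemma 6.1.** *All completions of $\mathcal H$ lie in one $\approx$-class, denoted $\kappa(\mathcal H)$. Moreover, suppose that $\mathcal H'$ is also transverse to $\Phi$, that every hole of $\mathcal H$ lies in a hole of $\mathcal H'$, and that the two agree outside the holes of $\mathcal H'$. Then $\kappa(\mathcal H)=\kappa(\mathcal H')$.*

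*Proof.* Given two completions, make their systems of curves disjoint. Stabilize each completion along the curves of the other, using the same genera. We obtain two foliations of one manifold that agree outside a disjoint union of threaded blocks, one for each hole. Apply Lemma 3.1 and Proposition 4.3 to these blocks one at a time.

For the second statement, note that a completion of a shrunken hole is also a completion of the original hole. So we may shrink the holes of $\mathcal H$ until those inside any one hole $C'$ of $\mathcal H'$ have disjoint vertical projections.

Choose the curves $\gamma_{C'}$. For the holes of $\mathcal H$ inside $C'$, use parallel copies of $\gamma_{C'}$ that run vertically through the whole of $C'$. These parallel tubes together form a single tube around $\gamma_{C'}$, of genus zero if $C'$ contains no holes. The resulting completion of $\mathcal H$ is therefore also a completion of $\mathcal H'$. ∎

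### 6.2. The class depends only on the flow

**Proposition 6.2.** *If $\mathcal H$ and $\mathcal H'$ are perforated foliations transverse to $\Phi$, then $\kappa(\mathcal H)=\kappa(\mathcal H')$.*

*Proof.* Suppose first that they have the same flat germ along a screen $Z$ that misses the holes of both. Triangulate the associated spine, and shrink all holes until they lie over interiors of triangles. We make $\mathcal H$ agree with $\mathcal H'$ in three steps.

*Vertices.* In a thin box around a vertex fiber, write the two foliations as families of graphs $u$ and $u'$, parametrized so that they agree on that fiber. They then agree at all levels near $Z$. Interpolating from $u$ to $u'$ with a bump function on the base is an isotopy along $\Phi$, fixed near $Z$. After these isotopies, $\mathcal H=\mathcal H'$ near every vertex fiber.

*Edges.* Consider a rectangle over an edge. The foliations agree near its boundary. Thicken a slightly smaller rectangle to a box
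$$C=e\times[-3\delta,3\delta]\times I.$$
We may assume that $C$ misses $Z$ and all holes, that its top and bottom lie in common leaves, and that the foliations agree near its top, its bottom, and its two faces over $\partial e$. The boxes for different rectangles may be taken disjoint.

Define $\mathcal H_1$ to be $\mathcal H$ outside $C$ and $\mathcal H'$ on $e\times[-\delta,\delta]\times I$. Declare the two remaining parts of $C$ to be holes. This is a perforated foliation.

Making all of $C$ a hole turns $\mathcal H$ and $\mathcal H_1$ into the same perforated foliation. So $\kappa(\mathcal H_1)=\kappa(\mathcal H)$ by Lemma 6.1. Make this replacement for every rectangle.

*Triangles.* The two perforated foliations now agree near the boundary of every prism, and their holes lie in the interiors of the prisms. Make a slightly smaller box in each prism a hole. The two perforated foliations become equal, and Lemma 6.1 applies again.

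In the general case, Lemma 5.2 provides a screen $Z$ of disks in leaves of $\mathcal H$ and a disjoint screen $Z'$ of disks in leaves of $\mathcal H'$. By Lemma 5.3, some perforated foliation $\mathcal H''$ agrees with $\mathcal H$ near $Z$ and with $\mathcal H'$ near $Z'$. The first case gives
$$\kappa(\mathcal H)=\kappa(\mathcal H'')=\kappa(\mathcal H').\qquad∎$$

By Lemma 5.3 and Proposition 6.2, every conservative flow has a well-defined class $\kappa(\Phi)$. A foliation transverse to $\Phi$ is a perforated foliation with no holes and is its own completion. It therefore belongs to $\kappa(\Phi)$.

### 6.3. The class is unchanged by homotopy

**Proposition 6.3.** *If conservative flows $\Phi_0$ and $\Phi_1$ on $M$ are homotopic as nonsingular vector fields, then $\kappa(\Phi_0)=\kappa(\Phi_1)$.*

*Proof.* By (F2), join them by a smooth path of conservative flows $\Phi_s$. Fix $s$, and choose a smooth perforated foliation $\mathcal H$ transverse to $\Phi_s$.

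For $s'$ near $s$, a $C^1$-small isotopy carries the holes of $\mathcal H$, with their fibers, to boxes for $\Phi_{s'}$. Transversality is an open condition, so the image of $\mathcal H$ is a perforated foliation transverse to $\Phi_{s'}$. The isotopy carries completions to completions. Thus $\kappa(\Phi_s)$ is locally constant in $s$. ∎

**Corollary 6.4.** *Topological taut foliations of one manifold with homotopic plane fields are related by moves other than twists.*

*Proof.* Apply (F1), Proposition 6.3 and (G2). No twist has been used so far. ∎

### 6.4. Two cusps make the class persist under surgery

Let $A$ be an embedded annulus transverse to $\Phi$. The closed 2-form defining $\Phi$ restricts to an area form on $A$. Cut along $A$, and reglue by an area-preserving Dehn twist of either sign supported in its interior. This gives a conservative flow $\Phi_A$ on a manifold obtained by surgery along the core of $A$.

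**Proposition 6.5.** $\kappa(\Phi_A)=\kappa(\Phi)$.

*Proof.* By Lemma 5.3, choose a smooth perforated foliation $\mathcal H$ with a flat germ along $A$. The curves $\gamma_C$ meet a slightly larger annulus in finitely many points. A leaf-preserving isotopy supported in the germ moves these points out of $A$.

A thin product neighbourhood $A\times I$ then misses all the holes and all the curves $\gamma_C$. It is therefore a cusped solid torus in a completion $\mathcal F$ of $\mathcal H$.

The regluing takes place within a leaf, so it turns $\mathcal H$ into a perforated foliation $\mathcal H_A$ transverse to $\Phi_A$. The same curves and blocks complete $\mathcal H_A$, and this completion is obtained from $\mathcal F$ by a twist on $A\times I$. Both foliations are taut, and the twist misses a closed transversal, by the same leaf-preserving isotopy. ∎

**Corollary 6.6.** *Let $\mathcal F$ be a topological taut foliation of $M$, and let $L\subset M$ be a framed link. Moves other than twists take $\mathcal F$ to a foliation of a manifold obtained from $M$ by inserting tubes away from $L$, in which the components of $L$ are cores of disjoint cusped solid tori whose cusps realize the framing.*

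*Proof.* Choose $\Phi$ by (F1). Isotope $L$ to be nowhere tangent to $\Phi$, so that it is the core of a union of transverse annuli. Adding a small kink changes the framing of such an annulus by $\pm1$, so we may realize the given framing.

Construct a completion as in the first two paragraphs of the preceding proof. It is related to $\mathcal F$ without twists, by Proposition 6.2 and (G2). ∎

### 6.5. There is only one class

We claim that **any two taut foliations are $\approx$-equivalent**, in either category.

Let $\mathcal F_0$ and $\mathcal F_1$ be taut foliations of $M_0$ and $M_1$. By (F1), (F3) and Proposition 6.3, we have $\mathcal F_i\in\kappa(\Phi_i)$, where $\Phi_i$ is conservative and adapted to an open book $(S_i,\phi_i)$. After positive stabilizations of the open books, we may assume that $S_0=S_1=S$.

Write $\phi_i^{-1}$ as a product of Dehn twists, and place the corresponding annuli in distinct pages. These annuli are transverse to $\Phi_i$. Regluing along them gives a conservative flow $\Psi_i$ adapted to the open book $(S,\mathrm{id})$. By Proposition 6.5, $\kappa(\Psi_i)=\kappa(\Phi_i)$.

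The flows $\Psi_0$ and $\Psi_1$ lie on the same manifold. Both are positively transverse to the pages and positively tangent to the binding, so their convex combinations are nonsingular. Hence $\kappa(\Psi_0)=\kappa(\Psi_1)$ by Proposition 6.3. This proves the claim.

**Theorem 6.7.** *Any two topological taut foliations are related by a finite sequence of moves through taut foliations. In particular, each is obtained in this way from the fibration of $T^3$ by tori.*

*Proof.* When $r=0$, the relations $\approx$ and $\sim$ coincide. ∎

**Theorem 6.8.** *Two smooth taut foliations are related by smooth moves through taut foliations if and only if they are foliated cobordant. Each is so related to a foliated circle bundle over a surface whose holonomy is supported in an arc.*

*Proof.* We first check that every smooth move preserves the class in $H_3(B\overline\Gamma_1;\mathbb Z)$. If a move replaces $V$ by $V'$, the change in this class is represented by the closed manifold $V'\cup(-V)$, with the Haefliger structure obtained by folding along the common boundary.

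- For a twist, the $I$-coordinate defines this structure globally, so it is pulled back from an interval.
- For a shear, both pieces are products of a circle and a square, compatibly with the gluing. The structure is pulled back from the union of the two squares, a 2-sphere.
- For a stabilization, the structure is pulled back from the circle factor.

In each case the classifying map factors through a complex of dimension at most two, so the change is zero.

Let $\mathcal T$ be the fibration of $T^3$. By the claim, every smooth taut foliation satisfies $\mathcal F\sim\mathcal T\cdot x$ for some $x$. Forming $\mathcal T\cdot x$ along a circle factor of $T^3$ exhibits it as a foliated circle bundle of the stated kind. Its cobordism class is $\mu(x)$.

If $\mathcal F'\sim\mathcal T\cdot x'$ is cobordant to $\mathcal F$, then $\mu(x)=\mu(x')$. By (G3), $x=x'$. Hence $\mathcal F\sim\mathcal F'$ by Lemma 4.2. ∎

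## 7. An additional construction using transverse links

The surgeries of Section 6 take place along curves in leaves. If only the resulting manifold is prescribed, transverse curves suffice.

**Proposition 7.1.** *Given a taut foliation of $N$, every 3-manifold is obtained from $N$ by surgery on a link transverse to it.*

*Proof.* By the Lickorish–Wallace theorem, the desired manifold $M$ is obtained by surgery on a link $K\subset N$. Orient $K$, and isotope it so that each component is an alternating concatenation of ascending and descending transverse arcs.

By tautness, each descending arc $\delta$ lies in a closed transversal $\gamma_\delta$. In general position, these curves are embedded and disjoint, and $\gamma_\delta\cap K=\delta$.

Let $A_\delta$ be a thin annulus with core $\gamma_\delta$. Give a neighbourhood $A_\delta\times[-1,1]$ coordinates $(\theta,s,u)$, with $\theta\in\mathbb R/\mathbb Z$ increasing along $\gamma_\delta$. Perturb $K$ so that it meets this neighbourhood only in $\delta$, which crosses from $u=-1$ to $u=1$. Along $\delta$, the coordinate $\theta$ decreases by less than a full turn.

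Let $f$ increase from $0$ to $1$ on $[-1,1]$. The annulus twists
$$(\theta,s,u)\longmapsto(\theta+f(u),s,u)$$
extend by the identity to a homeomorphism of the exterior of $L_0=\bigcup_\delta\partial A_\delta$. Along the image of each $\delta$, the coordinate $\theta$ has a net increase. Straightening these arcs isotopes the image of $K$, in the complement of $L_0$, to a link $K'$ that ascends everywhere.

The link $K'\cup L_0$ is transverse to the foliation, and its exterior is homeomorphic to that of $K\cup L_0$. The manifold $M$ is a Dehn filling of the latter exterior, and therefore of the former. ∎

## References

[C1] D. Calegari, *Problems in foliations and laminations of 3-manifolds*, Proc. Sympos. Pure Math. 71 (2003).

[C2] D. Calegari, *Leafwise smoothing laminations*, Algebr. Geom. Topol. 1 (2001).

[DG] F. Ding and H. Geiges, *A Legendrian surgery presentation of contact 3-manifolds*, Math. Proc. Cambridge Philos. Soc. 136 (2004).

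[DR] C. Delman and R. Roberts, *Persistently foliar composite knots*, arXiv:1905.04838.

[EM] Y. Eliashberg and N. Mishachev, *Introduction to the h-principle*, Amer. Math. Soc., 2002.

[Ga1] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[Ga2] D. Gabai, *Taut foliations of 3-manifolds and suspensions of $S^1$*, Ann. Inst. Fourier 42 (1992).

[Ge] H. Geiges, *An introduction to contact topology*, Cambridge Univ. Press, 2008.

[Gi] E. Giroux, *Géométrie de contact: de la dimension trois vers les dimensions supérieures*, Proc. ICM 2002, vol. II.

[Gr] M. Gromov, *Partial differential relations*, Springer, 1986.

[Is] I. Ishii, *Flows and spines*, Tokyo J. Math. 9 (1986).

[KR] W. Kazez and R. Roberts, *Taut foliations*, Comm. Anal. Geom. 27 (2019).

[Li] W. B. R. Lickorish, *A representation of orientable combinatorial 3-manifolds*, Ann. of Math. 76 (1962).

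[LM] F. Laudenbach and G. Meigniez, *Regularization of $\Gamma_1$-structures in dimension 3*, preprint, 2009.

[M1] J. Mather, *The vanishing of the homology of certain groups of homeomorphisms*, Topology 10 (1971).

[M2] J. Mather, *Integrability in codimension 1*, Comment. Math. Helv. 48 (1973).

[Ni] Y. Ni, *Some applications of Gabai's internal hierarchy*, arXiv:1111.0914.

[Su] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

[T1] W. Thurston, *Noncobordant foliations of $S^3$*, Bull. Amer. Math. Soc. 78 (1972).

[T2] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974).

[T3] W. Thurston, *Existence of codimension-one foliations*, Ann. of Math. 104 (1976).
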